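\documentclass[10pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{\Large\bfseries Hydrodynamic limit of repulsive Riesz flows at the hypersingular threshold\\ and its failure beyond it}
\author{Claude}
\date{Autonomous unpublished manuscript}
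\maketitle

\begin{abstract}
We study the deterministic gradient flow of $N$ particles with repulsive potential $|x|^{-s}$ in dimension $d\ge2$, at and above the exponent $s=d$ where mean-field theory ends. The hydrodynamic limit in this range was previously known only for $d=1$. For $s=d$ we derive the porous medium equation $\partial_t\rho=\frac12\Delta\rho^2$ in every dimension, without noise or mollification, as long as the limiting solution is regular. Free boundaries are allowed. For smooth positive densities on a torus the result is unconditional and uniform in time. It follows from a relative energy estimate that is uniform across the threshold, with error
\[
 |s-d|+\frac1{\log N}.
\]
For $s=d$ we also prove propagation of chaos from tensorized initial laws, although their expected energy is infinite. For every $s>d$ and $d\ge2$, we then construct data on a torus, with energy arbitrarily close to optimal, whose evolution converges to no equation $\partial_t\rho=A\Delta\rho^{1+s/d}$ with $A>0$. In dimensions $8$ and $24$ these data can be taken exactly well prepared. The one-dimensional theorem for hypersingular interactions therefore does not extend to all dimensions.
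\end{abstract}

\section{Introduction}

\subsection{Model and motivation}
Let $d\ge2$, and let $\X$ be either $\R^d$ or a flat torus. We consider the system
\begin{equation}\label{eq:particles}
 \dot x_i=\frac{s\,c_s}{N Z_N}\sum_{j\ne i}\frac{x_i-x_j}{|x_i-x_j|^{s+2}},
 \qquad 1\le i\le N,
\end{equation}
with $s\ge d-\frac12$. On a torus the sum includes all periodic images of $x_j$. The constants only fix the unit of time:
\begin{equation}\label{eq:normalization}
 \eps:=s-d,\qquad a:=N^{-1/d},\qquad
 Z_N:=\int_{a^2}^1\tau^{-\eps/2}\,\frac{\mathrm d\tau}{\tau},\qquad
 c_s:=\pi^{-d/2}\,8^{\eps/2}\,\Gamma(s/2).
\end{equation}
The prefactor in \eqref{eq:particles} is of order $1/N$ for $s<d$, of order $1/(N\log N)$ for $s=d$, and of order $N^{-s/d}$ for $s>d$.

For $s<d$ the potential is locally integrable, and the limit $N\to\infty$ is a nonlocal mean-field equation. For $s\ge d$, the hypersingular range, the energy is carried by pairs at vanishing distance and a local equation is expected. The minimal energy of configurations with limiting density $\rho$ is proportional to $\int\rho^{1+s/d}$ \cite{HS,HLSS}. The Wasserstein gradient flow of this functional is the porous medium equation
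\begin{equation}\label{eq:pme-general}
 \partial_t\rho=A\,\Delta\rho^{1+s/d},\qquad A>0 .
\end{equation}
At $s=d$, in our normalization, it reads
\begin{equation}\label{eq:pme}
 \partial_t\rho=\nabla\!\cdot(\rho\nabla\rho)=\tfrac12\Delta\rho^2 .
\end{equation}
The question is whether the particles follow this equation. The obstacle is that the stress they exert depends on their microscopic arrangement. In the absence of noise, nothing forces that arrangement to stay close to optimal.

\subsection{Hydrodynamic convergence and propagation of chaos}
We write $X_N=(x_1,\dots,x_N)$ and $\mu_N=N^{-1}\sum_i\delta_{x_i}$. A sequence of initial configurations is \emph{well prepared} for $\rho_0$ if $\mu_N\rightharpoonup\rho_0$ and its energy is asymptotically minimal under this constraint. A hydrodynamic limit asserts that $\mu_N(t)\rightharpoonup\rho_t$ for all such sequences. Propagation of chaos concerns instead the initial law $\rho_0^{\otimes N}$. For $s\ge d$ this is a separate question, because the expected initial energy is infinite.

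\subsection{Related work}
For $s<d$, convergence to regular solutions is proved by the modulated energy method of Duerinckx and Serfaty \cite{Duerinckx,Serfaty,NRS}. Sharp commutator estimates are due to Rosenzweig and Serfaty and to Hess-Childs, Rosenzweig, and Serfaty \cite{RS,HRS}. Jiang, Qiao, Wu, and Zhang \cite{JQWZ} keep the negative force-error term in the energy identity and couple it with the quadratic transport cost. They thereby reach bounded densities for $s=d-2$ and critical Besov regularity for $d-2<s<d$. In the latter range the estimates carry the error $N^{s/d-1}$, and they give no information at $s=d$.

For $s\ge d$, the known deterministic results are one-dimensional. Oelschl\"ager \cite{Oelschlager} treated $s\ge2$ under strong assumptions on the gaps between particles. McSwiggen and Serfaty \cite{MS} recently proved convergence to \eqref{eq:pme-general} on the line for all $s\ge1$ and all well-prepared data. Their proof uses the convexity of the energy on ordered configurations. They record the case $s\ge d\ge2$ as open.

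In higher dimensions, porous medium equations have been derived from deterministic particles with a smooth kernel whose range is much larger than the interparticle distance \cite{Oelschlager,CCP,CEW}. The kernel in \eqref{eq:particles} has no such mesoscopic cutoff.

\subsection{Main contributions}
\begin{enumerate}
\item \emph{The hydrodynamic limit at the threshold.}
Theorem~\ref{thm:main} compares \eqref{eq:particles} with regular solutions of \eqref{eq:pme}, for every $d\ge2$ and every configuration. The constants are uniform in $|s-d|\le\frac12$, and the error is $|s-d|+1/\log N$. For $s=d$ this gives the hydrodynamic limit for all well-prepared data. For fixed $s>d$ it bounds the deviation from \eqref{eq:pme}.

\item \emph{Tensorized initial laws.}
Theorem~\ref{thm:chaos} proves propagation of chaos at $s=d$, at the level of trajectories. The excess energy of independent samples is dissipated before the particles have moved by one interparticle distance.

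\item \emph{Failure beyond the threshold.}
Theorem~\ref{thm:counter} shows that, for $s>d$, data of almost optimal energy need not converge to \eqref{eq:pme-general}. For $d\in\{8,24\}$, well-prepared data need not converge to it either.
\end{enumerate}

\subsection{Coupling the relative energy with a decomposition in scales}
The usual modulated energy is undefined for $s\ge d$, since a smooth density then has infinite Riesz energy. We subtract from the discrete energy the tangent of $\frac12\int\rho^2$ at the reference solution, as in the relative energy method \cite{LT}. As in \cite{JQWZ}, the resulting identity contains the mean-square force error with a negative sign, and this term then controls the transport cost.

To estimate the commutator we write the potential as a superposition of heat kernels. Decompositions by scale are used for $s<d$ in \cite{HRS}, and a multiscale mollification metric appears in \cite{NS}. Let $m_\tau$ be the empirical measure after heat flow for time $\tau$. The stress at that scale is the scalar pressure $\frac12m_\tau^2$, plus an anisotropic part of size $\tau|\nabla m_\tau|^2$. At $s=d$, about $\log N$ scales carry equal weight. Their pressures add up, whereas their anisotropic parts telescope:
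\begin{equation}\label{eq:telescope}
 \int_{a^2}^1\tau\|\nabla m_\tau\|_{L^2}^2\,\frac{\mathrm d\tau}\tau\le\frac12\|m_{a^2}\|_{L^2}^2 .
\end{equation}
The total anisotropy thus costs a single scale, and the relative energy pays for it. For $s>d$ only about $1/(s-d)$ scales matter, and the anisotropy survives in the limit.

\subsection{Outline of the proof and organization}
Section~\ref{sec:results} states the results. Section~\ref{sec:identities} proves the lower bound, the dissipation identity, and the commutator estimate. Section~\ref{sec:convergence} combines them. Section~\ref{sec:chaos} treats the initial layer for independent particles, and Section~\ref{sec:counter} contains the counterexample.

\section{Main results}\label{sec:results}
Throughout, $N\ge2^d$ and the initial positions are distinct. Constants may depend on $d$ and $\X$, and never depend on $N$. Functions on a torus are identified with periodic functions on $\R^d$.

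\subsection{Notation for the theorem statements}
Let $p_\tau$ be the heat kernel of $\X$, so that $\partial_\tau p_\tau=\Delta p_\tau$. Put $p_\infty=1/|\X|$ on a torus and $p_\infty=0$ on $\R^d$. We define
\begin{equation}\label{eq:weight}
 w(\tau):=\frac{\tau^{-\eps/2}}{Z_N},\qquad
 \nu(\mathrm d\tau):=w(\tau)\frac{\mathrm d\tau}{\tau},\qquad
 \kappa_N:=\max_{a^2\le\tau\le1}w(\tau).
\end{equation}
Thus $\nu([a^2,1])=1$. For $\eps\ne0$ we have $2\kappa_N=|\eps|/(1-a^{|\eps|})$, and for $\eps=0$ we have $2\kappa_N=d/\log N$. Since $x/(1-e^{-x})\le1+x$ for $x>0$,
\begin{equation}\label{eq:kappa}
 |s-d|\le2\kappa_N\le|s-d|+\frac d{\log N}.
\end{equation}

The pair potential and the energy are
\begin{equation}\label{eq:energy}
 W:=\int_0^1p_{2\tau}\dd\nu+\int_1^\infty(p_{2\tau}-p_\infty)\dd\nu,\qquad
 H_N:=\frac1{2N^2}\sum_{i\ne j}W(x_i-x_j).
\end{equation}
On $\R^d$, direct integration gives $W(z)=c_s|z|^{-s}/Z_N$. On a torus, $\nabla W$ is the periodization of the Euclidean gradient, which converges absolutely because $s>d-1$. In both cases \eqref{eq:particles} reads $\dot x_i=-N\nabla_{x_i}H_N$, and hence
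\begin{equation}\label{eq:dissipation}
 \frac{\mathrm d}{\mathrm dt}H_N=-\frac1N\sum_i|\dot x_i|^2 .
\end{equation}
The potential is bounded below and diverges at the origin, so the flow is global and free of collisions.

We write $q_\pm=\max\{\pm q,0\}$.

\begin{definition}[Regular solution]\label{def:regular}
Let $I=[0,T]$, or $I=[0,\infty)$ if $\X$ is a torus. A family of probability densities $(\rho_t)_{t\in I}$, supported in a fixed compact set, is a regular solution of \eqref{eq:pme} if $\rho=q_+$ for a function $q\in C^1(I\times\X)$ with the following properties. It has three continuous spatial derivatives, and $\partial_tq$ is bounded. For some $K\ge1$ and $b\in L^1(I)\cap L^\infty(I)$,
\[
 |q|+|\nabla q|\le K,\qquad |\nabla^2q|+|\nabla^3q|\le b(t),\qquad |\theta|\le b(t)\,q_-,
\]
where $\theta:=|\nabla q|^2+q\Delta q-\partial_tq$. The associated velocity is $u:=-\nabla q$.
\end{definition}

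Since $\theta=0$ where $q\ge0$, the Lipschitz function $\rho$ solves $\partial_t\rho+\dv(\rho u)=0$, which is \eqref{eq:pme}.

\begin{remark}\label{rem:examples}
On a torus, every smooth and strictly positive $\rho_0$ generates a regular solution on $[0,\infty)$, with $q=\rho$. Indeed, the equation is then uniformly parabolic, and the solution converges to a constant exponentially fast in every $C^k$ norm.

On $\R^d$, suppose that $\rho$ is smooth up to a smooth free boundary on which $\nabla\rho\ne0$. Extend it to a smooth function $q$ that is negative outside the support and equal to $-1$ far away. Then $\theta$ is Lipschitz and vanishes on the support, so $|\theta|\le Cq_-$. This covers the Barenblatt solutions on compact subintervals of $(0,\infty)$. See \cite{Koch,DHL} for further solutions of this kind.
\end{remark}

Given a regular solution, the relative energy and the mean-square force error are
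\begin{equation}\label{eq:F}
 F_N:=H_N-\int q\dd\mu_N+\frac12\int\rho^2,\qquad
 r_N:=\frac1N\sum_i|\dot x_i-u(x_i)|^2 .
\end{equation}
With $m_\tau:=p_\tau*\mu_N$, we also introduce the nonnegative quantity $\cE_N:=\cR_N+\cM_N$, where
\begin{equation}\label{eq:E}
 \cR_N:=\int_{a^2}^1\!\int_\X\Bigl(\frac12(m_\tau-\rho)^2+q_-m_\tau\Bigr)\dd x\dd\nu(\tau),\qquad
 \cM_N:=\int_0^{a^2}\frac1{2N^2}\sum_{i\ne j}p_{2\tau}(x_i-x_j)\dd\nu(\tau).
\end{equation}
The first term measures the error in the density at all scales above the interparticle distance. The second is the energy stored below that distance.

\subsection{Riesz interactions at and near the threshold}

\begin{theorem}[Quantitative hydrodynamic limit]\label{thm:main}
Let $d\ge2$ and $|s-d|\le\frac12$. Let $\rho$ be a regular solution of \eqref{eq:pme} on $I$, and let $X_N$ solve \eqref{eq:particles}. Set
\[
 A_N:=|F_N(0)|+|s-d|+\frac1{\log N}.
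\]
There is a constant $C$, depending only on $d$, $\X$, $K$, and $\|b\|_{L^1(I)}$, such that
\begin{equation}\label{eq:main}
 \sup_{t\in I}\bigl(|F_N(t)|+\cE_N(t)\bigr)+\int_Ir_N(t)\dd t\le CA_N .
\end{equation}
For every Lipschitz function $\varphi\in L^2(\X)$,
\begin{equation}\label{eq:weak}
 \sup_{t\in I}\Bigl|\int\varphi\dd(\mu_N(t)-\rho_t)\Bigr|
 \le C\bigl(\|\varphi\|_{L^2}+\|\nabla\varphi\|_{L^\infty}\bigr)A_N^{1/2}.
\end{equation}
If $y_1,\dots,y_N$ solve $\dot y_i=u_t(y_i)$, then for every $T\in I$,
\begin{equation}\label{eq:traj}
 \frac1N\sum_i\sup_{0\le t\le T}|x_i(t)-y_i(t)|^2
 \le C\Bigl(\frac1N\sum_i|x_i(0)-y_i(0)|^2+TA_N\Bigr).
\end{equation}
\end{theorem}

\begin{corollary}[Well-prepared data]\label{cor:prepared}
Let $s=d$, or more generally $s=s_N\to d$, and let $\rho$ be a regular solution on $I$. Every sequence with $\mu_N(0)\rightharpoonup\rho_0$ satisfies $\liminf H_N(0)\ge\frac12\int\rho_0^2$. If $H_N(0)\to\frac12\int\rho_0^2$, then
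\[
 \mu_N(t)\rightharpoonup\rho_t,\qquad H_N(t)\to\frac12\int\rho_t^2
\]
uniformly for $t\in I$, and $\int_Ir_N\to0$. In particular, for every smooth positive density on a torus, the convergence is uniform on $[0,\infty)$.
\end{corollary}

Lemma~\ref{lem:data} gives explicit data with $|F_N(0)|\le C\kappa_N$. For these, the right-hand side of \eqref{eq:main} is $O(1/\log N)$ at $s=d$.

Estimate \eqref{eq:traj} also applies to laws. Let $\rho_N(t)$ be the law of $X_N(t)$. Integrating against an optimal coupling of $\rho_N(0)$ and $\rho_0^{\otimes N}$ gives
\[
 \frac1NW_2^2\bigl(\rho_N(t),\rho_t^{\otimes N}\bigr)
 \le C\Bigl(\frac1NW_2^2\bigl(\rho_N(0),\rho_0^{\otimes N}\bigr)+t\int A_N\dd\rho_N(0)\Bigr).
\]

\subsection{Tensorized initial laws}

\begin{theorem}[Propagation of chaos at $s=d$]\label{thm:chaos}
Let $s=d\ge2$, and let $\rho$ be a regular solution on $[0,T]$. Let $X_N(0)$ have law $\rho_0^{\otimes N}$, and let $\dot y_i=u_t(y_i)$ with $y_i(0)=x_i(0)$. Then, for every $t_0\in(0,T)$,
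\[
 \frac1N\sum_i\sup_{0\le t\le T}|x_i(t)-y_i(t)|^2
 +\sup_{t_0\le t\le T}\cE_N(t)+\int_{t_0}^Tr_N\dd t\longrightarrow0
 \quad\text{in probability}.
\]
Consequently, for fixed $k$ and $t\in[0,T]$, the law of $(x_1(t),\dots,x_k(t))$ converges narrowly to $\rho_t^{\otimes k}$.
\end{theorem}

\subsection{Hypersingular interactions}
Now fix $s>d$. A periodic configuration is a set $P=\Lambda+\{z_1,\dots,z_k\}$, where $\Lambda\subset\R^d$ is a lattice and the $z_l$ are distinct modulo $\Lambda$. If $\varrho$ is its number of points per unit volume, we put
\[
 E_s(P):=\varrho^{-s/d}\,\frac1k\sum_{l=1}^k\ \sum_{z\in P\setminus\{z_l\}}|z-z_l|^{-s},
 \qquad C_{s,d}:=\inf_PE_s(P).
\]
The quantity $E_s$ is invariant under rotations and dilations. By choosing a primitive vector of the dual lattice, we may therefore assume that the first coordinates of the points of $\Lambda$ form the set $\mathbb Z$. We denote the first coordinate by $x^1$. On $\X=\R^d/\Lambda$ it is defined modulo $1$.

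For even $n$, we place the particles at the points of $P/n$ that lie in the slab $S=\{0\le x^1<\frac12\}\subset\X$. Then
\begin{equation}\label{eq:slab}
 N=\frac{kn^d}2,\qquad \mu_N(0)\rightharpoonup\rho_0:=\frac{\mathbf 1_S}{|S|}.
\end{equation}
We measure energy in the usual hypersingular normalization,
\[
 \mathcal H_N:=N^{-1-s/d}\sum_{i\ne j}\sum_{\lambda\in\Lambda}|x_i-x_j+\lambda|^{-s}.
\]

\begin{theorem}[Failure of the porous medium limit for $s>d$]\label{thm:counter}
Let $d\ge2$ and $s>d$, and let $P$ be a periodic configuration.
\begin{enumerate}
\item[(i)] The data \eqref{eq:slab} satisfy $\limsup\mathcal H_N\le E_s(P)\int\rho_0^{1+s/d}$. Every sequence of configurations with $\mu_N\rightharpoonup\rho_0$ satisfies $\liminf\mathcal H_N\ge C_{s,d}\int\rho_0^{1+s/d}$.
\item[(ii)] Let $A,T>0$, and let $\rho$ be the bounded weak solution of \eqref{eq:pme-general} with datum $\rho_0$. There is no subsequence along which the evolution of \eqref{eq:slab} satisfies $\mu_N(t)\rightharpoonup\rho_t$ for all $t\in[0,T]$.
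\end{enumerate}
\end{theorem}

We combine this with the theorem of Cohn, Kumar, Miller, Radchenko, and Viazovska \cite{CKMRV}. It states that the $E_8$ and Leech lattices minimize the energy per point, among all configurations of the same density in $\R^8$ and $\R^{24}$, for every potential that is a completely monotonic function of squared distance. The potential $|x|^{-s}$ is of this type, so these lattices attain $C_{s,d}$.

\begin{corollary}\label{cor:counter}
Let $d\in\{8,24\}$ and $s>d$. There are well-prepared data on a flat torus, with bounded limiting density, whose evolution does not converge to the solution of \eqref{eq:pme-general} for any $A>0$. The same holds in every dimension $d\ge2$ in which $C_{s,d}$ is attained. In every dimension $d\ge2$, it holds for data whose energy is within a factor $1+\delta$ of optimal, for any prescribed $\delta>0$.
\end{corollary}

\section{Basic identities and estimates}\label{sec:identities}
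In this section $|s-d|\le\frac12$ and $\rho$ is a regular solution. Constants depend only on $d$, $\X$, and $K$. We drop the index $N$ from $\mu_N$, $\kappa_N$, $\cR_N$, $\cM_N$, and $\cE_N$.

\subsection{Decomposition in scales}
Set
\[
 e(\tau):=\|m_\tau\|_{L^2}^2=\iint p_{2\tau}(x-y)\dd\mu\dd\mu,\qquad
 e^\circ(\tau):=\frac1{N^2}\sum_{i\ne j}p_{2\tau}(x_i-x_j).
\]
Then $e'=-2\|\nabla m_\tau\|_{L^2}^2$, so $e$ is nonincreasing. Since $N^{-1}=a^d$,
\begin{equation}\label{eq:diagonal}
 0\le e(\tau)-e^\circ(\tau)=\frac{p_{2\tau}(0)}N\le C\Bigl(\frac{a^2}{\tau}\Bigr)^{d/2},\qquad 0<\tau\le1 .
\end{equation}
The weight $w$ is at most $\kappa$ on $[a^2,1]$, and it changes by a bounded factor when $\tau$ is doubled. Therefore
\begin{equation}\label{eq:moments}
 \int_{a^2}^1\Bigl(\sqrt\tau+\frac a{\sqrt\tau}\Bigr)\dd\nu\le4\kappa,\qquad
 \nu\bigl([a^2/2,2a^2]\bigr)\le C\kappa .
\end{equation}
For Lipschitz $\psi$ we have
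\begin{equation}\label{eq:mollify}
 \Bigl|\int\psi\,m_\tau-\int\psi\dd\mu\Bigr|\le C\sqrt\tau\,\|\nabla\psi\|_{L^\infty}.
\end{equation}

Let $W_\infty$ denote the second integral in \eqref{eq:energy}. It satisfies
\begin{equation}\label{eq:far}
 |W_\infty(z)|+|z|\,|\nabla W_\infty(z)|\le C/Z_N\le C\kappa,
\end{equation}
where $|z|$ is the distance to the origin in $\X$. On $\R^d$ this follows from $p_{2\tau}+|z||\nabla p_{2\tau}|\le C\tau^{-d/2}$. On a torus it follows from the exponential decay of $p_{2\tau}-p_\infty$ in $C^1$.

\subsection{Lower bound}
For real $m$ and $q$,
\begin{equation}\label{eq:square}
 \tfrac12m^2-qm+\tfrac12q_+^2=\tfrac12(m-q_+)^2+q_-m .
\end{equation}
Let $\delta(\tau)\ge0$ be the integral of this expression over $\X$ with $m=m_\tau$. Then $\cR=\int_{a^2}^1\delta\dd\nu$. Since $\|\rho\|_{L^2}^2\le K$,
\begin{equation}\label{eq:e-delta}
 e(\tau)\le4\delta(\tau)+2K .
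\end{equation}

\begin{lemma}\label{lem:lower}
There is a constant $C_0$ such that, for every configuration,
\[
 |F_N-\cE|\le C_0\kappa,\qquad \int q_-\dd\mu\le\cR+C_0\kappa .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:far}, and then by \eqref{eq:diagonal} and \eqref{eq:moments},
\[
 H_N=\cM+\frac12\int_{a^2}^1e^\circ\dd\nu+O(\kappa)
 =\cM+\frac12\int_{a^2}^1e\dd\nu+O(\kappa).
\]
By \eqref{eq:mollify} and \eqref{eq:moments},
\[
 \int q\dd\mu=\int_{a^2}^1\!\int q\,m_\tau\dd x\dd\nu+O(\kappa).
\]
Since $\nu([a^2,1])=1$, identity \eqref{eq:square} gives the first estimate. The second follows from \eqref{eq:mollify} and \eqref{eq:moments} with $\psi=q_-$.
\end{proof}

\subsection{Dissipation identity}
For $\tau>0$, define the commutator at scale $\tau$ by
\[
 \mathcal C_\tau:=\iint\bigl(u(x)-u(y)\bigr)\cdot\nabla p_{2\tau}(x-y)\dd\mu(x)\dd\mu(y).
\]
The diagonal does not contribute to it.

\begin{proposition}\label{prop:identity}
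Along \eqref{eq:particles},
\begin{equation}\label{eq:identity}
 F_N'+r_N=\frac12\int_0^1\mathcal C_\tau\dd\nu+\int q\dv u\dd\mu-\frac12\int\rho^2\dv u+\int\theta\dd\mu+O(b\kappa).
\end{equation}
\end{proposition}

\begin{proof}
Write $v(x_i)=\dot x_i$. The continuity equation gives $\frac{\mathrm d}{\mathrm dt}\int\rho^2=-\int\rho^2\dv u$. By \eqref{eq:dissipation} and $\nabla q=-u$,
\[
 F_N'=\int\bigl(-|v|^2+v\cdot u-\partial_tq\bigr)\dd\mu-\frac12\int\rho^2\dv u .
\]
The definition of $\theta$ reads $-\partial_tq=\theta+q\dv u-|u|^2$. Moreover,
\[
 -|v|^2+v\cdot u-|u|^2=-|v-u|^2-v\cdot u .
\]
Finally, since $\nabla W$ is odd,
\[
 -\int v\cdot u\dd\mu=\frac1{2N^2}\sum_{i\ne j}\bigl(u(x_i)-u(x_j)\bigr)\cdot\nabla W(x_i-x_j)
 =\frac12\int_0^1\mathcal C_\tau\dd\nu+O(b\kappa).
\]
The last step uses \eqref{eq:far} and $|\nabla u|\le b$.
\end{proof}

\subsection{Commutator estimate}

\begin{lemma}\label{lem:one-scale}
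For $0<\tau\le1$,
\begin{align}
 |\mathcal C_\tau|&\le Cb\,e^\circ(2\tau),\label{eq:comm-small}\\
 \Bigl|\mathcal C_\tau+\int m_\tau^2\dv u\Bigr|&\le Cb\bigl(\tau\|\nabla m_\tau\|_{L^2}^2+\tau e(\tau)\bigr).\label{eq:comm-large}
\end{align}
\end{lemma}

\begin{proof}
The Euclidean heat kernel satisfies
\[
 |z||\nabla p_{2\tau}(z)|\le Cp_{4\tau}(z),\qquad
 -z\,p_\tau(z)=2\tau\nabla p_\tau(z),\qquad
 |z|^2p_\tau(z)\le C\tau p_{2\tau}(z).
\]
On a torus we apply these relations to each periodic image and sum. The first relation, together with $|\nabla u|\le b$, gives \eqref{eq:comm-small}.

For \eqref{eq:comm-large}, oddness and the semigroup property give
\[
 \mathcal C_\tau=2\int u\cdot(p_\tau*\nabla m_\tau)\dd\mu
 =2\int\bigl(p_\tau*(u\mu)\bigr)\cdot\nabla m_\tau .
\]
In the convolution evaluated at $z$, expand
\[
 u(x)=u(z)+\bigl((x-z)\cdot\nabla\bigr)u(z)+O(b|x-z|^2).
\]
The other two relations yield
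\[
 p_\tau*(u\mu)=u\,m_\tau+2\tau(\nabla m_\tau\cdot\nabla)u+O(b\,\tau\,m_{2\tau}).
\]
The first term contributes $-\int m_\tau^2\dv u$ to $\mathcal C_\tau$. The second contributes at most $Cb\tau\|\nabla m_\tau\|_{L^2}^2$ in absolute value. Since $\|m_{2\tau}\|_{L^2}\le\|m_\tau\|_{L^2}$, the third contributes at most $Cb\tau\|m_\tau\|_{L^2}\|\nabla m_\tau\|_{L^2}$. Young's inequality completes the proof.
\end{proof}

The next proposition is the weighted form of \eqref{eq:telescope}.

\begin{proposition}\label{prop:sum}
For every configuration,
\[
 \int_0^{a^2}e^\circ(2\tau)\dd\nu
 +\int_{a^2}^1\bigl(\tau\|\nabla m_\tau\|_{L^2}^2+\tau e(\tau)\bigr)\dd\nu\le C(\cE+\kappa).
\]
\end{proposition}

\begin{proof}
By a change of variable, \eqref{eq:e-delta}, and \eqref{eq:moments},
\[
 \int_0^{a^2}e^\circ(2\tau)\dd\nu
 \le C\int_0^{2a^2}e^\circ\dd\nu
 \le C\cM+C\int_{a^2}^{2a^2}e\dd\nu\le C(\cM+\cR+\kappa).
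\]
The same two estimates give $\int_{a^2}^1\tau e\dd\nu\le4\cR+C\kappa$.

For the gradient term we integrate by parts, using $w'=-\eps w/(2\tau)$:
\[
 \int_{a^2}^1\tau\|\nabla m_\tau\|_{L^2}^2\dd\nu
 =-\frac12\int_{a^2}^1w\,e'\dd\tau
 \le\frac12w(a^2)e(a^2)+\frac{|\eps|}4\int_{a^2}^1e\dd\nu .
\]
The last term is at most $|\eps|(\cR+K)\le C(\cR+\kappa)$, by \eqref{eq:e-delta} and \eqref{eq:kappa}. For the boundary term, monotonicity of $e$ together with \eqref{eq:diagonal} and \eqref{eq:moments} gives
\[
 w(a^2)e(a^2)\le C\int_{a^2/2}^{a^2}e\dd\nu\le C(\cM+\kappa).\qedhere
\]
\end{proof}

\section{Convergence to the porous medium equation}\label{sec:convergence}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: the differential inequality.}
We estimate the right-hand side of \eqref{eq:identity}. By \eqref{eq:comm-small} and Proposition~\ref{prop:sum}, the scales $\tau\le a^2$ contribute at most $Cb(\cE+\kappa)$. The same bound holds for $\int\theta\dd\mu$, by Lemma~\ref{lem:lower} and $|\theta|\le bq_-$.

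For $a^2\le\tau\le1$, apply \eqref{eq:comm-large}, and apply \eqref{eq:mollify} with $\psi=q\dv u$. This gives
\[
 \frac12\mathcal C_\tau+\int q\dv u\dd\mu-\frac12\int\rho^2\dv u
 =-\int\Bigl(\frac12m_\tau^2-qm_\tau+\frac12\rho^2\Bigr)\dv u
 +O\Bigl(b\bigl(\tau\|\nabla m_\tau\|_{L^2}^2+\tau e(\tau)+\sqrt\tau\bigr)\Bigr).
\]
By \eqref{eq:square}, the first term on the right is at most $Cb\,\delta(\tau)$. We integrate against $\nu$, which has unit mass on $[a^2,1]$. Proposition~\ref{prop:sum} and \eqref{eq:moments} then yield
\begin{equation}\label{eq:closed}
 F_N'+r_N\le Cb(t)\,(\cE+\kappa).
\end{equation}

\emph{Step 2: comparison.}
Put $G:=F_N+2C_0\kappa$. Lemma~\ref{lem:lower} gives $\cE+C_0\kappa\le G\le\cE+3C_0\kappa$. Hence $G'+r_N\le CbG$, and Gronwall's lemma yields
\[
 G(t)+\int_0^tr_N\le G(0)\,e^{C\|b\|_{L^1}} .
\]
Together with \eqref{eq:kappa}, this proves \eqref{eq:main}.

\emph{Step 3: empirical measure and trajectories.}
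By \eqref{eq:mollify} and \eqref{eq:moments},
\[
 \Bigl|\int\varphi\dd(\mu-\rho)\Bigr|
 \le\int_{a^2}^1\|\varphi\|_{L^2}\|m_\tau-\rho\|_{L^2}\dd\nu+C\kappa\|\nabla\varphi\|_{L^\infty}
 \le\|\varphi\|_{L^2}\sqrt{2\cR}+C\kappa\|\nabla\varphi\|_{L^\infty}.
\]
Since $\kappa$ is bounded, \eqref{eq:weak} follows.

Next, $|\dot x_i-\dot y_i|\le|\dot x_i-u(x_i)|+b|x_i-y_i|$. Therefore
\[
 \sup_{t\le T}|x_i-y_i|\le e^{\|b\|_{L^1}}\Bigl(|x_i(0)-y_i(0)|+\int_0^T|\dot x_i-u(x_i)|\dd t\Bigr).
\]
Squaring, averaging in $i$, and using \eqref{eq:main} gives \eqref{eq:traj}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:prepared}]
Since $\int q\rho=\int\rho^2$, at every time
\begin{equation}\label{eq:H-F}
 H_N-\frac12\int\rho^2=F_N+\int q\dd(\mu-\rho).
\end{equation}
At $t=0$ the last integral tends to zero. Lemma~\ref{lem:lower} gives $F_N\ge-C_0\kappa$, which proves the lower bound. For well-prepared data $F_N(0)\to0$, so $A_N\to0$ and Theorem~\ref{thm:main} applies.

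For the convergence of the energy, write $q=\rho-q_-$ in \eqref{eq:H-F}. The part involving $\rho$ tends to zero by \eqref{eq:weak} with $\varphi=\rho_t$. The part involving $q_-$ tends to zero by Lemma~\ref{lem:lower}. Both limits are uniform in time.
\end{proof}

\begin{lemma}[Explicit initial data]\label{lem:data}
Suppose that $\min_{i\ne j}|x_i-x_j|\ge a/L$ and $W_\infty(\mu_N,\rho_0)\le La$, where $W_\infty(\cdot,\cdot)$ is the $\infty$-Wasserstein distance. Then $|F_N(0)|\le C\kappa_N$, with $C$ depending also on $L$ and $\rho_0$.
\end{lemma}

\begin{proof}
For $\tau\le a^2$, separation gives $e^\circ(\tau)\le C(a^2/\tau)^{d/2}e^{-ca^2/\tau}$. Also $w(\tau)\le\kappa(a^2/\tau)^{1/4}$ in this range. Hence $\cM\le C\kappa$.

For $\tau\ge a^2$, the transport bound gives $|m_\tau-p_\tau*\rho_0|\le Ca\tau^{-1/2}p_{2\tau}*\rho_0$. It also gives $\int q_-m_\tau\le C(a+\sqrt\tau)$. Since $\rho_0$ is Lipschitz with compact support, $\|p_\tau*\rho_0-\rho_0\|_{L^2}\le C\sqrt\tau$. Thus $\delta(\tau)\le C(a/\sqrt\tau+\sqrt\tau)$, and \eqref{eq:moments} gives $\cR\le C\kappa$. We conclude by Lemma~\ref{lem:lower}.
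\end{proof}

For a smooth positive density on a torus, one obtains such data as the image of a regular grid under a diffeomorphism that transports the uniform measure to $\rho_0$.

\section{Tensorized initial data}\label{sec:chaos}
In this section $s=d$, so that $Z_N=2\log(1/a)$ and $c_d|\mathbb S^{d-1}|=2$.

\subsection{Relaxation of a small cluster}
The constants in the next lemma do not depend on the initial energy.

\begin{lemma}\label{lem:cluster}
Let at most $n$ points of $\R^d$, with initial diameter at most $D\le1$, solve
\[
 \dot x_i=\sum_{j\ne i}\frac{x_i-x_j}{|x_i-x_j|^{d+2}}+f_i(t),\qquad |f_i|\le B .
\]
Put $t_*(n,B,D):=\frac D4\bigl(n(n/D)^{d+1}+B\bigr)^{-1}$. Then, for $t\le t_*$,
\[
 |x_i(t)-x_i(0)|\le\frac{7D}4,\qquad
 \int_0^t\sum_{i\ne j}|x_i-x_j|^{-d}\dd t'\le4n(1+Bt).
\]
\end{lemma}

\begin{proof}
Fix a unit vector $\omega$. Put $h_i=x_i\cdot\omega$ and $\ell=D/(2n)$. For a nonempty set $J$ of indices, let $\bar h_J$ be the average of $h_i$ over $J$, and define
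\[
 M(t):=\max_J\bigl(\bar h_J(t)+\ell|J|\bigr).
\]
Let $J$ be a maximizer. Comparison with $J\setminus\{i\}$ gives $h_i\ge\bar h_J-(|J|-1)\ell$ for $i\in J$; this is trivial if $|J|=1$. Comparison with $J\cup\{j\}$ gives $h_j\le\bar h_J-(|J|+1)\ell$ for $j\notin J$. The points of $J$ are therefore at distance at least $2\ell=D/n$ from the other points.

The forces within $J$ cancel in $\bar h_J'$. Hence $M'\le n(n/D)^{d+1}+B$ almost everywhere. For $t\le t_*$ we obtain
\[
 \max_ih_i(t)\le M(t)\le\max_ih_i(0)+\frac D2+\frac D4 .
\]
Since $\omega$ is arbitrary, every point stays within $3D/4$ of the initial convex hull. This proves the first estimate.

Let $z$ be one of the initial positions, so that $|x_i-z|\le2$. Symmetrization gives
\[
 \frac{\mathrm d}{\mathrm dt}\sum_i|x_i-z|^2=\sum_{i\ne j}|x_i-x_j|^{-d}+2\sum_i(x_i-z)\cdot f_i .
\]
Integration in time proves the second estimate.
\end{proof}

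\subsection{The initial layer}

\begin{proposition}\label{prop:layer}
Under the assumptions of Theorem~\ref{thm:chaos}, fix $\eta\in(0,1)$. There are deterministic times $t_N\to0$ and events $\Omega_N$ with $\mathbb P(\Omega_N)\to1$ such that the following holds. On $\Omega_N$, no particle moves by more than $a$ during $[0,t_N]$. Moreover,
\[
 \limsup_{N\to\infty}\mathbb E\bigl[|F_N(t_N)|\,\mathbf 1_{\Omega_N}\bigr]\le C\eta,
\]
where $C$ does not depend on $\eta$.
\end{proposition}

\begin{proof}
\emph{Step 1: clusters and groups.}
Let $d_{ij}$ be the initial distances, put $R=aN^{-\eta}$, and fix an integer $n>1/(\eta d)$. Join $i$ and $j$ when $d_{ij}\le R$. Let $\Omega_N$ be the event that every connected component has at most $n$ points. Counting trees on $n+1$ vertices gives
\[
 \mathbb P(\Omega_N^c)\le C_nN^{n+1}R^{dn}=C_nN^{1-\eta dn}\to0 .
\]

We work on $\Omega_N$, with unit of length $R$ and unit of time $NZ_NR^{d+2}/(dc_d)$. In these units the prefactor in \eqref{eq:particles} equals one. On a torus we lift the configuration to $\R^d$.

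A component has fewer than $n^2$ mutual distances. There is thus an integer $0\le l\le n^2$ such that none of them lies in $(D,20D]$, where $D=20^{-l-1}$. Within that component, being at distance at most $D$ is an equivalence relation. We call its classes groups. Each group $G$ has diameter at most $D_G$ and lies at distance greater than $20D_G$ from all other particles. Here $D_*\le D_G\le\frac1{20}$, with $D_*=20^{-n^2-1}$.

\emph{Step 2: motion of the groups.}
Suppose that, up to some time, each particle has moved by at most $2D_G$, where $G$ is its group. The distance between particles of different groups is then at least $\frac45$ of its initial value. Initially, each ball of diameter one contains at most $n$ points. Since $|z|^{-d-1}$ is integrable at infinity, the force exerted on a particle from outside its group is bounded by a constant $B=B(n)$.

Set $t_*=t_*(n,B,D_*)$. Up to time $t_*$, Lemma~\ref{lem:cluster} improves the displacement bound to $7D_G/4$. By continuity, the bound holds on all of $[0,t_*]$. The lemma also bounds the time average of $\sum_{i\ne j\in G}|x_i-x_j|^{-d}$ over $[0,t_*]$ by a constant $C_n$.

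Let $t_N$ be the time $t_*$ in the original units. Then $t_N\to0$, and each particle moves by at most $R/10$ during $[0,t_N]$.

\emph{Step 3: energy at time $t_N$.}
The energy is nonincreasing, so $H_N(t_N)$ is at most its average over $[0,t_N]$. We have $W(z)\le(c_d|z|^{-d}+C)/Z_N$. Every group with at least two points contains a pair with $d_{ij}\le R$. Hence $H_N(t_N)\le U_N$ on $\Omega_N$, where
\[
 U_N:=\frac C{Z_N}+\frac{c_d}{2N^2Z_N}\sum_{i\ne j}
 \Bigl[\frac{C_n}{R^d}\mathbf 1_{d_{ij}\le R}
 +\frac{(5/4)^d}{d_{ij}^d}\mathbf 1_{D_*R\le d_{ij}\le a}
 +\frac{(1-R/a)^{-d}}{d_{ij}^d}\mathbf 1_{d_{ij}>a}\Bigr].
\]
We take expectations, using $\int\rho_0(x)\rho_0(x+z)\dd x\le\int\rho_0^2$. The first term in the bracket contributes $O(C_n/Z_N)$. The second contributes at most
\[
 \frac C{Z_N}\log\frac a{D_*R}\le C\eta+o(1).
\]
The third contributes at most
\[
 (1+o(1))\,\frac{c_d|\mathbb S^{d-1}|\log(1/a)}{2Z_N}\int\rho_0^2+\frac C{Z_N}
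 =\frac12\int\rho_0^2+o(1).
\]
Therefore $\mathbb EU_N\le\frac12\int\rho_0^2+C\eta+o(1)$.

On $\Omega_N$, the other two terms of $F_N(t_N)$ differ from their initial values by a deterministic $o(1)$. They are bounded, and their sum has initial expectation $-\frac12\int\rho_0^2$. As $U_N\ge0$, we get
\[
 \mathbb E\bigl[F_N(t_N)\mathbf 1_{\Omega_N}\bigr]\le C\eta+o(1).
\]
Finally, $|F_N|\le F_N+2C_0\kappa_N$ by Lemma~\ref{lem:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chaos}]
Let $Y_N$ be the quantity in the statement. On $\Omega_N$ we have $|x_i-y_i|\le a+Kt_N$ throughout $[0,t_N]$. Apply Theorem~\ref{thm:main} on $[t_N,T]$. By Proposition~\ref{prop:layer},
\[
 \limsup_{N\to\infty}\mathbb E\bigl[Y_N\mathbf 1_{\Omega_N}\bigr]\le C\eta .
\]
Since $\mathbb P(\Omega_N)\to1$ and $\eta$ is arbitrary, $Y_N\to0$ in probability.

By exchangeability, $x_i(t)-y_i(t)\to0$ in probability for each fixed $i$. The points $y_i(t)$ are independent with law $\rho_t$, which proves the last assertion.
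\end{proof}

\section{A counterexample in the hypersingular range}\label{sec:counter}
We now fix $s>d$ and $P$, and allow constants to depend on them. Symmetry forces the particles to move in rigid layers. As the layers separate, the pressure between them decays like the density to the power
\begin{equation}\label{eq:beta}
 \beta:=s-d+2>2 .
\end{equation}
Equation \eqref{eq:pme-general} requires the power $\gamma:=1+s/d$. The two differ when $d\ge2$:
\begin{equation}\label{eq:gap}
 \beta-\gamma=(s-d)\Bigl(1-\frac1d\Bigr)>0 .
\end{equation}

\subsection{Energy of the initial data}

\begin{proof}[Proof of Theorem~\ref{thm:counter}\,\textup{(i)}]
The configuration \eqref{eq:slab} is a subset of $P/n$ and contains equally many points of each of the $k$ types. The set $P/n$ has $N/|S|$ points per unit volume. Hence
\[
 \mathcal H_N\le E_s(P)|S|^{-s/d}=E_s(P)\int\rho_0^{1+s/d}.
\]

For the lower bound, let $Q\subset S$ be a cube of side $\ell$ containing $N_Q$ particles. Repeat these particles periodically with period $\ell+\delta$ in each direction. Each of them has interaction at most $C_{\ell,\delta}N_Q$ with the other copies. By the definition of $C_{s,d}$,
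\[
 \sum_{x_i\ne x_j\in Q}|x_i-x_j|^{-s}\ge C_{s,d}\,N_Q^{1+s/d}(\ell+\delta)^{-s}-C_{\ell,\delta}N_Q^2 .
\]
Here $N_Q/N\to|Q|/|S|$ and $N^2=o(N^{1+s/d})$. We divide by $N^{1+s/d}$, let $N\to\infty$, and then let $\delta\to0$. Summing over disjoint cubes that nearly fill $S$ gives the claim.
\end{proof}

\subsection{Layers and their pressure}
Let $\Lambda'=\Lambda\cap\{x^1=0\}$, a lattice of rank $d-1$. The initial configuration is invariant under translation by $\Lambda'/n$. By uniqueness for \eqref{eq:particles}, this invariance persists. Lifted to $\R^d$, the configuration is therefore a union of layers $\xi_j(t)+\Lambda'/n$, $j\in\mathbb Z$.

Let $h_j=\xi_j^1$ be the height of layer $j$. There are $M=kn/2$ layers per unit period. The first marginal of $\mu_N$ is the $1$-periodic measure
\[
 \lambda_n:=\frac1M\sum_j\delta_{h_j}.
\]
A layer exerts no normal force on itself, so
\[
 \dot h_j=\sum_{l\ne j}f_{jl},\qquad
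 f_{jl}:=\frac{sc_s}{NZ_N}\sum_{z\in\Lambda'/n}\frac{h_j-h_l}{|\xi_j-\xi_l+z|^{s+2}} .
\]
Note that $f_{jl}=-f_{lj}$, and that $f_{jl}$ has the sign of $h_j-h_l$. The prefactor is at most $Cn^{-s}$. Comparing the sum with an integral over $\R^{d-1}$ gives
\begin{equation}\label{eq:layer-force}
 |f_{jl}|\le Cn^{1-\beta}|h_j-h_l|^{-\beta}\qquad\text{whenever }|h_j-h_l|\ge1/n .
\end{equation}

We define the pressure across the plane of height $h$ by
\[
 \sigma_n(t,h):=\frac1M\sum_{h_l\le h<h_j}f_{jl}\ge0 .
\]
The sum converges because $\beta>2$. The function $\sigma_n$ is $1$-periodic in $h$, and antisymmetry of $f_{jl}$ gives
\begin{equation}\label{eq:jump}
 \partial_h\sigma_n=-\frac1M\sum_j\dot h_j\,\delta_{h_j}.
\end{equation}
Consequently, for every smooth $1$-periodic function $\varphi$,
\begin{equation}\label{eq:layer-weak}
 \frac{\mathrm d}{\mathrm dt}\int_{[0,1)}\varphi\dd\lambda_n=\int_0^1\varphi''\sigma_n\dd h .
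\end{equation}

Let $D_n(t)=M^{-1}\sum|\dot h_j|^2$, where the sum runs over one period. Up to an additive constant, $H_N$ is a bounded positive multiple of $\mathcal H_N$. By \eqref{eq:dissipation} and part (i),
\begin{equation}\label{eq:layer-diss}
 \int_0^\infty D_n(t)\dd t\le C .
\end{equation}

\begin{lemma}\label{lem:pressure}
There are constants $C,\delta_0>0$ with the following property. Let $\delta\le\delta_0$, $r\le\frac18$, and $n\ge1/r$. Suppose that at some time $t$ the interval $J=[h_0-2r,h_0+2r]$ satisfies $\lambda_n(J)\le9\delta r$. Then
\[
 \sup_{|h-h_0|\le r}\sigma_n(t,h)\le C\delta^\beta+C_rn^{2-\beta}+\bigl(9\delta rD_n(t)\bigr)^{1/2},
\]
where $C_r$ depends on $r$ but not on $n$ or $t$.
\end{lemma}

\begin{proof}
Apply the weak-type maximal inequality to the restriction of $\lambda_n$ to $J$. It provides an absolute constant $C_1$ and a point $h_*$ with $|h_*-h_0|\le r$ such that
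\[
 \lambda_n([h_*-\ell,h_*+\ell])\le C_1\delta\ell\qquad\text{for all }0<\ell\le r .
\]
Among the layers within distance $r$ of $h_*$, the $i$-th nearest on either side is then at distance at least $i/(C_1\delta M)$. If $\delta_0$ is small, this distance exceeds $1/n$. By \eqref{eq:layer-force}, pairs of such layers contribute to $\sigma_n(t,h_*)$ at most
\[
 \frac{Cn^{1-\beta}}M\,(C_1\delta M)^\beta\sum_{i,i'\ge1}(i+i')^{-\beta}\le C\delta^\beta .
\]

All other pairs that straddle $h_*$ are separated by more than $r$. At most $M^2(\ell+1)^2$ straddling pairs have separation at most $\ell$. Summing \eqref{eq:layer-force} over dyadic separations $\ell\ge r$ gives a contribution of at most $C_rn^{2-\beta}$.

Finally, for $|h-h_0|\le r$, \eqref{eq:jump} and the Cauchy--Schwarz inequality give
\[
 |\sigma_n(t,h)-\sigma_n(t,h_*)|\le\bigl(\lambda_n(J)D_n(t)\bigr)^{1/2}.\qedhere
\]
\end{proof}

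\subsection{Comparison with the porous medium equation}

\begin{proof}[Proof of Theorem~\ref{thm:counter}\,\textup{(ii)}]
We use three classical properties of bounded weak solutions of \eqref{eq:pme-general}: they are unique, they are continuous for $t>0$, and their supports propagate at finite speed \cite{Vazquez}. By uniqueness, $\rho$ depends only on $x^1$. Its marginal $\lambda=|\X|\rho$ has unit mass per period and solves
\[
 \partial_t\lambda=A'\partial_h^2\lambda^\gamma,\qquad A'=A|\X|^{1-\gamma}.
\]
Choose $t_0\in(0,T/2)$ so small that $\lambda=0$ for $t\le2t_0$ and $|h-\frac34|\le\frac18$.

Suppose that $\mu_N(t)\rightharpoonup\rho_t$ on $[0,T]$ along a subsequence. By \eqref{eq:layer-diss}, the curves $t\mapsto\lambda_n(t)$ are equicontinuous in the Wasserstein distance of the circle. Their convergence to $\lambda$ is therefore uniform in time.

\emph{Step 1: a region of small density.}
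Fix $\delta<\min\{\delta_0,1\}$. The function $\lambda(t_0,\cdot)$ is continuous, vanishes somewhere, and has mean one. Hence $\lambda(t_0,h_0)=\delta$ for some $h_0$. Choose $r_0\in(0,\min\{t_0,\frac18\})$ such that
\[
 \delta/2\le\lambda\le2\delta\qquad\text{for }|t-t_0|\le r_0,\ |h-h_0|\le2r_0 .
\]
Fix a smooth probability density $\chi$ supported in $(t_0-r_0,t_0+r_0)$, and let $r\le r_0$. For large $n$, the hypothesis of Lemma~\ref{lem:pressure} holds at all times in the support of $\chi$.

\emph{Step 2: the pressure required by the equation.}
Let $\psi_1$ and $\psi_2$ be smooth probability densities on the circle, supported within $r$ of $h_0$ and within $\frac18$ of $\frac34$, respectively. Let $\varphi$ be periodic with $\varphi''=\psi_1-\psi_2$. Since $\sigma_n\ge0$, identity \eqref{eq:layer-weak} gives
\[
 \iint\chi\psi_1\sigma_n\ge\iint\chi\varphi''\sigma_n=-\int\chi'\int_{[0,1)}\varphi\dd\lambda_n\dd t .
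\]
By the equation for $\lambda$, the right-hand side converges to
\[
 A'\iint\chi(\psi_1-\psi_2)\lambda^\gamma\ge A'(\delta/2)^\gamma .
\]

\emph{Step 3: the pressure exerted by the particles.}
Lemma~\ref{lem:pressure} and \eqref{eq:layer-diss} give
\[
 \limsup_{n\to\infty}\iint\chi\psi_1\sigma_n\le C\delta^\beta+C\|\chi\|_{L^2}\sqrt{\delta r}.
\]
We let $r\to0$ with $\chi$ fixed, and obtain $A'(\delta/2)^\gamma\le C\delta^\beta$. The constant $C$ does not depend on $\delta$. For small $\delta$ this contradicts \eqref{eq:gap}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:counter}]
If $E_s(P)=C_{s,d}$, part (i) of Theorem~\ref{thm:counter} shows that the data \eqref{eq:slab} are well prepared, and part (ii) applies to them. For $d=8$ and $d=24$, take $P$ to be the $E_8$ and the Leech lattice. For the last assertion, choose $P$ with $E_s(P)\le(1+\delta)C_{s,d}$. This is possible because $C_{s,d}>0$ \cite{HS}.
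\end{proof}

\section{Conclusion}
At $s=d$, the pressure of a Riesz gas is built from about $\log N$ scales, while its anisotropic stress costs only one. This is enough to derive the porous medium equation in every dimension, from well-prepared or independent particles, without any knowledge of optimal configurations. For $s>d$, the same estimate controls the deviation from \eqref{eq:pme} by $s-d$. The counterexample shows that a crystal can retain its microscopic structure under the flow and produce a different pressure law. This agrees with the Cauchy--Born description of crystalline solids \cite{EM}.

Three questions are not settled here. First, the positive results require a regular limiting solution, so they do not cover the filling of holes or discontinuous data such as \eqref{eq:slab}. Second, the counterexample is exactly well prepared only in dimensions where a periodic minimizer exists, which we use for $d=8$ and $d=24$. Third, it relies on symmetry, and it leaves open the limit of independent particles for fixed $s>d$.

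\end{document}
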